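# The model category of Grothendieck ∞-groupoids and its directed analogue

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every coherator, Grothendieck ∞-groupoids form a proper Quillen model category, Quillen equivalent to topological spaces. This requires no cofibrancy hypothesis and no bound on the arities of the operations. We also prove the directed form of the homotopy hypothesis: the weak ω-categories of Batanin and Leinster form a proper model category, which presents the coinductively complete $(\infty,\omega)$-categories. For every finite $n$, weak $n$-categories present $(n,n)$-categories and Grothendieck $n$-groupoids present homotopy $n$-types.

## Introduction

In *Pursuing Stacks* [Gr], Grothendieck proposed to describe homotopy types by globular sets carrying freely chosen compositions, inverses and coherences. These choices are recorded in a category called a coherator; a precise account was given by Maltsiniotis [Ma]. Ara [A1] developed the homotopy groups and weak equivalences of the resulting ∞-groupoids. His main theorem (Theorem 8.7 of op. cit.) concerns a model category whose objects are all fibrant: it says that the fundamental ∞-groupoid $\Pi_\infty X$ has the same homotopy groups as $X$. His paper ends with Grothendieck's conjecture that, for topological spaces, $\Pi_\infty$ induces an equivalence of homotopy categories.

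Henry [He] reduced this conjecture to a pushout conjecture, and Henry and Lanari [HL] proved the homotopy hypothesis in dimension 3. Further conditional results are due to Taylor [Ta]. The pushout conjecture was recently proved in the OpenAI preprint [O]: gluing an $(m+1)$-disk along its source to a *cellular* ∞-groupoid is a weak equivalence. This gives a left *semi*-model structure and its equivalence with spaces. It is proved for coherators in Ara's sense, whose generating operations of dimension $m$ have arities of dimension at most $m$.

Grothendieck's definition has a directed counterpart, the weak ω-categories of Batanin [Ba] and Leinster [Le]; see [Ma], [A2] and [Bo] for the relation between the two. Lack [La] constructed a model structure on bicategories, and Fujii, Hoshino and Maehara [F1, F2] studied candidates for the weak equivalences and fibrations in general. To our knowledge, neither the model structure nor the comparison with the homotopical definitions of higher categories was known in arbitrary dimension.

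We prove three results.

First, Grothendieck ∞-groupoids form a *proper Quillen model category* (Theorem 6.3). In particular, the pushout conjecture holds for all ∞-groupoids, cellular or not. This applies to Ara's coherators and also to those of [Ma], which have no bound on arities. For topological spaces, $\Pi_\infty$ is a right Quillen equivalence. In the generality of Ara's theorem, the whole homotopy type of $\Pi_\infty X$ is that of the derived mapping space from the terminal object to $X$ (Theorem 7.1).

Second, Batanin–Leinster weak ω-categories form a proper model category, with the weak equivalences of [F1]. Its underlying ∞-category is that of coinductively complete $(\infty,\omega)$-categories (Theorems 6.3 and 6.4).

Third, for every $n$, weak $n$-categories form a model category presenting $(n,n)$-categories, and $n$-groupoids form one presenting $n$-types (Theorem 7.5).

The proof compares an algebraic model $X$ with its realization $LX$, which is a space or an $(\infty,\omega)$-category. Two facts are needed. One is that attaching cells to *any* $X$ gives the same result in set-valued and in space-valued models; the argument adapts the free constructions of Nikolaus [Ni] and Bourke [Bo]. The other is that every cell of $LX$ whose boundary comes from $X$ itself comes from $X$. To prove it, we pass to a coskeleton and replace the globular directions by simplicial ones, one at a time, starting from the top. A coskeletal cutoff, followed by a descending induction with cylinders that fix the lower cells, is also the plan of [O]. We do not use the results of that paper.

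Section 1 sets up the language and Section 2 treats cell attachments. Section 3 recalls what we need about $(\infty,n)$-categories. Section 4 contains the descending construction, and Section 5 applies it to the realization. The model structure is built in Section 6. Section 7 gives the comparison theorems.

"∞-category" means $(\infty,1)$-category, as in [L1]. We write $\mathcal S$ for the ∞-category of spaces and $\mathcal P(A)$ for presheaves of spaces on $A$. Sets are regarded as discrete spaces. A map of spaces is *surjective* if it is so on $\pi_0$.

## 1. Globular spaces and coherators

**1.1. Globular spaces.** Let $\mathbb G$ be the globe category. A *globular space* is an object of $\mathcal P(\mathbb G)$; the discrete ones are the globular sets. We write $D_m$ for the representable globular set, $\partial D_m$ for its boundary (with $\partial D_0=\varnothing$), and $\operatorname{sk}_nA$ for the cells of dimension at most $n$ of a globular set $A$. We set $X(A)=\operatorname{Map}(A,X)$.

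A *boundary of dimension $m$* in $X$ is a point $b$ of $X(\partial D_m)$. For $m\ge1$, this is a pair $(x,y)$ of parallel $(m-1)$-cells. The fibre of $X_m\to X(\partial D_m)$ over $b$ is denoted by $X[b]$. We say that $X$ is *$n$-coskeletal* if $X[b]$ is contractible for all boundaries of dimension $>n$. Equivalently, $X(A)\simeq X(\operatorname{sk}_nA)$ for all $A$.

**1.2. Covers.** A map $f:X\to Y$ of globular spaces is an *$n$-cover* if $X[b]\to Y[fb]$ is surjective for every boundary $b$ of dimension at most $n$. It is a *cover* if it is an $n$-cover for all $n$.

**Lemma 1.3.**

1. *The $n$-covers are stable under composition and filtered colimits.*
2. *If $f$ and $gf$ are $n$-covers, so is $g$.*
3. *An $n$-cover between $n$-coskeletal objects is a cover.*

*Proof.* The condition says that $X_m\to Y_m\times_{Y(\partial D_m)}X(\partial D_m)$ is surjective for $m\le n$, which gives (1). Lifting cell by cell shows that every boundary of $Y$ of dimension at most $n+1$ comes from $X$, which gives (2). Assertion (3) is immediate. ∎

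**1.4. Theories and homotopy models.** Let $\Theta_0$ be the category of globular sums and globular maps [A1, Section 1]. A *theory* is a category $C$ with a functor $\Theta_0\to C$ that is bijective on objects and preserves globular sums. We write $C_{\le k}$ for the full subcategory of sums of dimension at most $k$. Joyal's category $\Theta$ is the theory of strict ω-categories.

A *homotopy model* of $C$ is a presheaf of spaces on $C$ sending globular sums to limits. Homotopy models form a presentable ∞-category $\operatorname{hMod}(C)$. The discrete ones are the *models*, and form the ordinary category $\operatorname{Mod}(C)$. Both are closed under filtered colimits of presheaves.

The forgetful functor $U:\operatorname{hMod}(C)\to\mathcal P(\mathbb G)$ is conservative and has a left adjoint $F$. For a globular sum $S$, the object $FS$ is the presheaf represented by $S$. We apply the terms of 1.1 and 1.2 to homotopy models through $U$.

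**1.5. Free theories.** A theory $C$ is *free* if it is the colimit of a tower $\Theta_0=C_0\to C_1\to\cdots$ of the following kind: $C_{i+1}$ is obtained from $C_i$ by freely adjoining a family of *generators* $h:D_m\to S$, with $m\ge1$, whose source and target are prescribed in $C_i$ [A1, 2.9–2.10]. Thus a model of $C_{i+1}$ is a model $X$ of $C_i$ together with maps $X(S)\to X_m$ having the prescribed boundaries. A free theory is *bounded* if $\dim S\le m$ for all its generators.

**1.6. Coherators.** A theory is *contractible* if $FS\to *$ is a cover for every $S$, that is, if every parallel pair $D_{m-1}\rightrightarrows S$ has a lifting. A *groupoidal coherator* is a free contractible theory. Its models are *Grothendieck ∞-groupoids*. This includes the coherators of [Ma] and, by Corollary 2.4, those of [A1].

A *categorical coherator* is a bounded free theory $C$, with a functor $\rho:C\to\Theta$ under $\Theta_0$, such that $FS\to\rho^*S$ is a cover for every $S$. Here $S$ also denotes the strict ω-category it generates. The models of $C$ are *weak ω-categories*.

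**Example 1.7.** The algebras of a globular operad $P$ are the models of the theory $C_P$ formed by the free algebras on globular sums [Be, Section 1]. Freely adjoining to $P$ an operation of dimension $m$ and arity $S$ equips an algebra with a map $X(S)\to X_m$ of prescribed boundary, and $\dim S\le m$. Hence $C_P$ is free and bounded if $P$ is built from the initial operad by a sequence of such extensions in positive dimensions.

The map $FS\to\rho^*S$ is a pullback of the map from $P$ to the terminal operad. So $C_P$ is a categorical coherator if, in addition, $P$ is contractible in Leinster's sense. Leinster's initial operad with contraction is of this kind (see [Le], [A2, Section 6.7] and [Bo]). Its algebras are the Batanin–Leinster weak ω-categories. In particular, categorical coherators exist.

## 2. Attaching cells

**Proposition 2.1.** *Let $C$ be a free theory and $X$ a model. Let $X\to Y$ be a pushout, in $\operatorname{hMod}(C)$, of a coproduct of maps $F\partial D_m\to FD_m$. Then $Y$ is a model and $X\to Y$ is injective. If $C$ is bounded and all the attached cells have dimension $>n$, then $X\to Y$ is bijective in dimensions $\le n$.*

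*Proof.* We prove the statement for each $C_i$ by induction, and then pass to the colimit. It is clear for $C_0$, since $\operatorname{hMod}(\Theta_0)\simeq\mathcal P(\mathbb G)$. Assume it for $C_i$ and put $\mathcal B=\operatorname{hMod}(C_i)$.

*1. Objects with chosen fillers.* For a generator $h:D_m\to S$ of $C_{i+1}$, define objects of $\mathcal B$ by
$$P_h=FS,\qquad Q_h=FS\amalg_{F\partial D_m}FD_m,$$
using the prescribed boundary of $h$. Let $C^+$ be the ∞-category obtained from $C_i$ by freely adjoining each arrow $h$ together with an identification of its boundary. Formally, one takes a pushout along $E\star\partial\Delta^1\to E\star\Delta^1$, where $E$ is the category of elements of $\partial D_m$.

Let $\mathcal A\subset\mathcal P(C^+)$ consist of the presheaves whose restriction lies in $\mathcal B$. An object of $\mathcal A$ is an object $Z$ of $\mathcal B$ with a section $s_h$ of
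$$\operatorname{Map}(Q_h,Z)\to\operatorname{Map}(P_h,Z)$$
for every $h$. The discrete objects of $\mathcal A$ are the models of $C_{i+1}$. If $Y$ is discrete, a morphism $Y\to Z$ of $\mathcal A$ consists of a morphism $f$ of $\mathcal B$ and, for every $h$ and every $y:P_h\to Y$, a path from $fs_h(y)$ to $s_h(fy)$ in the fibre over $fy$.

*2. The statement holds in $\mathcal A$.* Let $X$ be a discrete object of $\mathcal A$. Put $Y_{-1}=X$, and let $Y_0$ be the result of attaching the given cells in $\mathcal B$. Obtain $Y_{t+1}$ from $Y_t$ by pushing out along $P_h\to Q_h$ once for each pair $(h,y)$ such that $y:P_h\to Y_t$ does not factor through $Y_{t-1}$. By the induction hypothesis, the $Y_t$ are discrete and the transition maps are injective. Their union $Y$ has sections $s_h$, given by those of $X$ and by the attached cells.

For $Z$ in $\mathcal A$, let $M_t$ be the space of maps $f:Y_t\to Z$ equipped with the above paths for all $y$ factoring through $Y_{t-1}$. Then $\operatorname{Map}_{\mathcal A}(Y,Z)=\lim M_t$. A fibre of $M_{t+1}\to M_t$ is a product, over the new pairs $(h,y)$, of the spaces of extensions of $fy$ to $Q_h$ equipped with a path to $s_h(fy)$. These spaces are contractible, so $\operatorname{Map}_{\mathcal A}(Y,Z)\simeq M_0$. But $M_0$ is the space of morphisms $X\to Z$ of $\mathcal A$ with a filler for each attached cell. Thus $Y$ is the required pushout.

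In the bounded case, suppose that $Y_{t-1}\to Y_t$ is bijective in dimensions $\le n$. A new pair $(h,y)$ then has $n<\dim S\le m$, so the same holds for $Y_t\to Y_{t+1}$.

*3. Identification of $\mathcal A$.* This step follows the correspondence between monads and theories of [BG]. Let $j:C^+\to C_{i+1}$ be the canonical functor. The free object of $\mathcal A$ on a globular sum $S$ is built by attaching cells to the empty presheaf. It is therefore discrete, and so it is the restriction along $j$ of the presheaf represented by $S$.

For $Z$ in $\mathcal A$, the right Kan extension thus satisfies $(j_*Z)(S)\simeq Z(S)$. That is, the counit $j^*j_*Z\to Z$ is an equivalence. Since $j^*$ is conservative, it is an equivalence $\operatorname{hMod}(C_{i+1})\simeq\mathcal A$. This completes the induction.

*4. Passage to the colimit.* We have $\operatorname{hMod}(C)=\lim_i\operatorname{hMod}(C_i)$. Let $Y^i$ be the pushout formed in $\operatorname{hMod}(C_i)$. Then $Y=\operatorname{colim}_iY^i$ is a model of $C$, and by cofinality
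$$\operatorname{Map}_C(Y,Z)\simeq\lim_i\lim_{j\ge i}\operatorname{Map}_{C_i}(Y^j,Z)\simeq\lim_i\operatorname{Map}_{C_i}(Y^i,Z).$$
So $Y$ is the pushout in $\operatorname{hMod}(C)$. Injectivity, and bijectivity in low dimensions, pass to the colimit. ∎

**2.2. Cellular extensions.** A *cellular extension* is a transfinite composite of pushouts of maps $F\partial D_m\to FD_m$. Let $C$ be free. By the proposition, a cellular extension of a model may be computed either in $\operatorname{Mod}(C)$ or in $\operatorname{hMod}(C)$. Hence the inclusion $\operatorname{Mod}(C)\to\operatorname{hMod}(C)$ preserves pushouts along cellular extensions, and $FA$ is a model for every globular set $A$.

**2.3. Skeleta and coskeleta.** Let $C$ be free and bounded. The map $F\operatorname{sk}_nS\to FS$ is injective, and bijective in dimensions $\le n$. Hence a morphism $S\to S'$ of $C$ restricts uniquely to a morphism $F\operatorname{sk}_nS\to F\operatorname{sk}_nS'$.

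Write $f\equiv_n g$ if two morphisms have the same restriction, that is, if they agree on the cells of $\operatorname{sk}_nS$. This is a congruence on $C$. By convention, $\equiv_{-1}$ identifies all morphisms with the same source and target. For a homotopy model $X$, the formula
$$(\operatorname{cosk}_nX)(S)=\operatorname{Map}(F\operatorname{sk}_nS,X)=X(\operatorname{sk}_nS)$$
defines a presheaf on $C/\!\equiv_n$. Its underlying globular space is the $n$-coskeleton of $UX$.

**Corollary 2.4.** *A coherator in the sense of [A1] is a bounded groupoidal coherator.*

*Proof.* Such a theory is free and bounded, and boundaries $\partial D_m\to FS$ have fillers when $\dim S\le m$. If $\dim S>m$, let $S'\subset S$ be the $m$-dimensional source of $S$. It is a globular sum containing $\operatorname{sk}_{m-1}S$. By 2.3, the boundary factors through $FS'$, where it has a filler. ∎

## 3. Recollections on $(\infty,n)$-categories

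**3.1. Complete Segal Θ-spaces.** An *$(\infty,\omega)$-category* is a homotopy model $Z$ of $\Theta$ that is complete in the sense of Rezk [R2]. Completeness means that, for $x,y$ in $Z[b]$, the space of paths from $x$ to $y$ is identified with the union of the components of $Z[x,y]$ consisting of invertible cells. These objects form a reflective subcategory $\mathrm{Cat}_\omega$ of $\mathcal P(\Theta)$, closed under filtered colimits. It contains every strict ω-category whose only invertible cells are identities, and in particular the objects of $\Theta$.

Let $\mathrm{Cat}_r\subset\mathrm{Cat}_\omega$ consist of the objects whose cells of dimension $>r$ are invertible. Thus $\mathrm{Cat}_0=\mathcal S$ consists of the constant presheaves. The inclusion of $\mathrm{Cat}_r$ has a right adjoint, the *$r$-core*, which discards the non-invertible cells of dimension $>r$.

For $N\ge r$, an *$(N,r)$-category* is an object $Z$ of $\mathrm{Cat}_r$ such that $Z[b]$ is discrete for all boundaries of dimension $N$. These form a reflective subcategory of $\mathrm{Cat}_r$. The reflection $Z\to\tau_NZ$ induces a bijection on $\pi_0Z[b]$ in dimensions $\le N$ [GH, Section 6.1].

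Let $\mathrm{Cosk}_n\subset\mathrm{Cat}_\omega$ consist of the $n$-coskeletal objects. In such an object the cells of dimension $>n$ are invertible. By completeness, $Z[b]$ is then empty or contractible in dimension $n$, and discrete in dimension $n-1$. So for $r<n$:

- the $r$-core of an object of $\mathrm{Cosk}_n$ is an $(n-1,r)$-category;
- conversely, every $(n-1,r)$-category is $n$-coskeletal.

It follows that, for $Z$ in $\mathrm{Cat}_r$ and $r<n$, the map $Z\to\tau_{n-1}Z$ is a reflection of $Z$ into $\mathrm{Cosk}_n$.

**3.2. Iterated Segal spaces.** Let $\mathrm{CSS}_d\subset\mathcal P(\Delta^d)$ be the reflective subcategory of complete $d$-fold Segal spaces, with $\mathrm{CSS}_0=\mathcal S$. We denote the reflection by $\Lambda$ and identify spaces with constant objects. A *Segal object* is a simplicial object $Y$ of $\mathrm{CSS}_d$ that satisfies the Segal condition and for which $Y_0$ is a space. We use the following three facts.

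**(S1)** Restriction along the functor $\delta:\Delta^d\to\Theta$, given by $\delta(m_1,\dots,m_d)=[m_1](\delta(m_2,\dots,m_d),\dots,\delta(m_2,\dots,m_d))$, is an equivalence $\mathrm{Cat}_d\simeq\mathrm{CSS}_d$. See [BS] and [Ha].

**(S2)** A map from a Segal object $Y$ to an object $Y'$ of $\mathrm{CSS}_{d+1}$ exhibits $Y'$ as $\Lambda Y$ if and only if $Y_0\to Y'_0$ is surjective and
$$Y_1\to Y'_1\times_{Y'_0\times Y'_0}(Y_0\times Y_0)$$
is an equivalence. See [L2, Theorem 1.2.13], and also [GH, Section 5].

**(S3)** Let $I$ be a nonempty set and $EI$ the simplicial set $p\mapsto I^{p+1}$. Then $\Lambda$ inverts the projection
$$(EI\times\Delta[q])\boxtimes\Delta[\vec m]\to\Delta[q]\boxtimes\Delta[\vec m],$$
where $\boxtimes$ is the external product and $\Delta[\vec m]$ is representable on $\Delta^d$. Indeed, for $Z$ in $\mathrm{CSS}_{d+1}$, each $Z_{\bullet,\vec m}$ is a complete Segal space [JS, Lemma 2.8]. Complete Segal spaces are local for $EI\times\Delta[q]\to\Delta[q]$, which is the nerve of an equivalence of categories [R1].

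**3.3. Reversible cells.** In a coherator, choose identity operations and compositions in codimension 1. In the categorical case, choose them above those of $\Theta$. The *reversible* cells of a homotopy model form the largest class of cells of positive dimension with the following property: for each member $u:x\to y$, there are a cell $u':y\to x$ and members
$$u'*u\to1_x,\qquad u*u'\to1_y.$$
The same definition applies to homotopy models of $\Theta$.

Morphisms preserve reversibility. Covers also reflect it. Indeed, by lifting $u'$ and then the two witnesses, one sees that the cells with reversible image form a class with the stated property.

An $(\infty,\omega)$-category is *coinductively complete* if its reversible cells are invertible. We write $\mathrm{Cat}^{\mathrm{co}}_\omega$ for the ∞-category of these. By descending induction on the dimension of cells, it contains every $\mathrm{Cat}_r$.

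**Lemma 3.4.** *A cover $f:Z\to Z'$ in $\mathrm{Cat}_\omega$ with coinductively complete source is an equivalence.*

*Proof.* Since $f$ reflects reversibility, it reflects invertibility. Each map $Z[b]\to Z'[fb]$ is surjective. By completeness, the map it induces on paths from $x$ to $y$ is a pullback of $Z[x,y]\to Z'[fx,fy]$. Induction on $j$, for all $b$ at once, shows that these maps are $j$-connected for every $j$. They are therefore equivalences, and so is $f$. ∎

**3.5. Coinductive completion.** Ozornova, Rovelli and Walde [ORW] prove that $\mathrm{Cat}^{\mathrm{co}}_\omega$ is an accessible localization of $\mathrm{Cat}_\omega$. They also prove that the maps it inverts are exactly those that are surjective, up to a reversible cell, on the cells with any given boundary. In particular, the reflection of any object into $\mathrm{Cat}^{\mathrm{co}}_\omega$ is a cover. We use this only in Sections 6 and 7, and not for groupoids.

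## 4. From globular to simplicial directions

In this section, $C$ is a categorical coherator and $R=\rho^*:\mathrm{Cat}_\omega\to\operatorname{hMod}(C)$.

**4.1. The categories $K_k$ and the sums $S\langle p\rangle$.** For $k\ge0$, put
$$K_k=C_{\le k}/\!\equiv_{k-1}.$$
The category $K_0$ is terminal. In an object of $\Theta_{\le k}$, parallel $k$-cells are equal. So $\rho$ induces a functor $K_k\to\Theta_{\le k}$.

Fix $k$, and let $S$ be a globular sum of dimension at most $k$. Define $S\langle p\rangle$ by replacing each $k$-cell $c$ of $S$ with parallel $k$-cells $c_0,\dots,c_p$, joined by $(k+1)$-cells $c_0\to c_1\to\dots\to c_p$. This is a globular sum: its tree is obtained by putting $p$ leaves on each vertex of height $k$. Let $\iota_i:S\to S\langle p\rangle$ be the inclusion $c\mapsto c_i$. If $\dim S<k$, then $S\langle p\rangle=S$.

**Lemma 4.2.** *Let $\alpha:[p]\to[q]$ be a morphism of $\Delta$. Let $f_0,\dots,f_p:S\to S'$ be morphisms of $C_{\le k}$ with the same image in $K_k$. There is a morphism $f:S\langle p\rangle\to S'\langle q\rangle$ of $C$ such that*
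$$f\iota_i=\iota_{\alpha(i)}f_i\qquad(0\le i\le p).$$
*Its image in $K_{k+1}$ is unique, and $\rho f$ depends only on $\alpha$ and $\rho f_0$.*

*Proof.* The maps $\iota_{\alpha(i)}f_i$ agree on $\operatorname{sk}_{k-1}S$. Indeed, the $f_i$ agree there and take values in $F\operatorname{sk}_{k-1}S'$, on which all the $\iota_j$ coincide. So these maps define $f$ on $\operatorname{sk}_kS\langle p\rangle$. This proves the last sentence.

It remains to find, for each $k$-cell $c$ of $S$ and each $i\ge1$, a cell of $FS'\langle q\rangle$ from $\iota_{\alpha(i-1)}f_{i-1}(c)$ to $\iota_{\alpha(i)}f_i(c)$. These two cells are parallel. By the definition of a categorical coherator, it suffices to find a cell between their images in the strict ω-category $S'\langle q\rangle$.

The images are $\iota_a(x)$ and $\iota_b(x)$, where $a\le b$ and $x=\rho f_0(c)$. A cell $\iota_a(x)\to\iota_b(x)$ exists when $x$ is a generating $k$-cell or an identity. In general, $x$ is a composite of such cells along cells of dimension $<k$, and we compose the corresponding $(k+1)$-cells. ∎

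**4.3. A span of categories.** Let $\mathcal D_k$ be the category whose objects are the pairs $(S,p)$ with $\dim S\le k$, and whose morphisms are the tuples $(\alpha,f_0,\dots,f_p)$ of the lemma. Composition is given by
$$(\beta,g_\bullet)(\alpha,f_\bullet)=\big(\beta\alpha,(g_{\alpha(i)}f_i)_i\big).$$
We have functors
$$K_{k+1}\xleftarrow{\ u\ }\mathcal D_k\xrightarrow{\ v\ }K_k\times\Delta,$$
where $u(S,p)=S\langle p\rangle$ and $v$ is the projection. The functoriality of $u$ follows from the uniqueness in the lemma. Taking all the $f_i$ equal embeds $C_{\le k}\times\Delta$ in $\mathcal D_k$.

The construction of the lemma, carried out in $\Theta$, gives a functor $w_k:\Theta_{\le k}\times\Delta\to\Theta_{\le k+1}$ such that
$$\rho u=w_k(\rho\times1)v. \tag{1}$$
The composite of $w_0,\dots,w_{d-1}$ is the functor $\delta$ of (S1).

We also write $u$ and $v$ for their products with $\Delta^d$. We write $v_!$ for left Kan extension of presheaves of spaces.

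**Lemma 4.4.** *Let $Y$ be a presheaf on $\mathcal D_k\times\Delta^d$. For every $S$, the map $Y(S,-)\to(v_!Y)(S,-)$ of $\mathcal P(\Delta\times\Delta^d)$, given by the unit, is inverted by $\Lambda$.*

*Proof.* Both sides preserve colimits in $Y$, so we may assume that $Y$ is represented by $(S',q,\vec m)$. The map is then the coproduct of the projections
$$(EI\times\Delta[q])\boxtimes\Delta[\vec m]\to\Delta[q]\boxtimes\Delta[\vec m],$$
where $I$ runs through the $\equiv_{k-1}$-classes in $C(S,S')$. We conclude by (S3). ∎

**4.5. Mixed models.** A *$(k,d)$-model* is a functor $X:K_k^{\mathrm{op}}\to\mathrm{CSS}_d$ that sends globular sums to limits, and such that $X(S)$ is a space whenever $\dim S<k$. We extend $X$ by limits to globular sets of dimension at most $k$. A $(0,d)$-model is just an object of $\mathrm{CSS}_d$.

To give a globular space is to give three things: its restriction $B$ to dimensions $<k$; the globular space $H$ of its cells of dimension $\ge k$; and a map from $H$ to the constant globular space $B(\partial D_k)$. We define the underlying globular space $UX$ of a $(k,d)$-model by taking for $B$ the restriction of $X$, and $H=U(X(D_k))$. Likewise, a Segal object $Y$ has an underlying globular space, with $k=1$, $B=Y_0$ and $H=UY_1$.

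For a $(k+1,d)$-model $X$, define $\Psi X:K_k^{\mathrm{op}}\to\mathrm{CSS}_{d+1}$ by
$$\Psi X(S)=\Lambda\big((v_!u^*X)(S,-)\big).$$

**Proposition 4.6.** *The functor $\Psi X$ is a $(k,d+1)$-model. There is a natural cover $UX\to U\Psi X$, which induces equivalences on the spaces of cells with a given boundary of dimension $>k$.*

*Proof.* Put $Y(S)=X(S\langle\bullet\rangle)$. This is a Segal object, because $X(S)$ is a space and
$$S\langle p\rangle=S\langle1\rangle\amalg_S\dots\amalg_SS\langle1\rangle.$$
By Lemma 4.4, we have $\Psi X(S)\simeq\Lambda Y(S)$, naturally in $S\in C_{\le k}$. If $\dim S<k$, then $Y(S)$ is the space $X(S)$, and hence so is $\Psi X(S)$.

Suppose that $S$ has $l$ cells of dimension $k$. Then $S\langle p\rangle$ is obtained by gluing $l$ copies of $D_k\langle p\rangle$ to $\operatorname{sk}_{k-1}S$ along $\partial D_k$. Therefore
$$Y(S)\simeq X(\operatorname{sk}_{k-1}S)\times_{X(\partial D_k)^l}Y(D_k)^l.$$
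The two conditions of (S2) are stable under finite products and under base change along a map of spaces. Since $\mathrm{CSS}_{d+1}$ is closed under limits, the same formula holds with $\Lambda Y$ in place of $Y$. Thus $\Psi X$ sends globular sums to limits.

The globular spaces $UX$ and $U\Psi X$ agree in dimensions $<k$. Their parts of dimension $\ge k$ are $UY(D_k)$ and $U\Lambda Y(D_k)$, both lying over $X(\partial D_k)$. By (S2), the completion map is surjective on $k$-cells, and an equivalence on the spaces of higher cells with given boundary. ∎

**4.7. The functor $\Phi_n$.** Let $n\ge1$ and let $X$ be a homotopy model of $C$. By 2.3, $\operatorname{cosk}_nX$ restricts to an $(n+1,0)$-model, whose underlying globular space is the $n$-coskeleton of $UX$. Applying $\Psi$ a total of $n+1$ times gives an object
$$\Phi_nX\in\mathrm{CSS}_{n+1}\simeq\mathrm{Cat}_{n+1}.$$

**Proposition 4.8.**

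1. *The object $\Phi_nX$ is $n$-coskeletal, and there is a natural $n$-cover $\gamma:UX\to U\Phi_nX$.*
2. *The functor $\Phi_n$ sends $n$-covers to equivalences.*
3. *There is a natural equivalence $\Phi_nRZ\simeq Z$ for $Z$ in $\mathrm{Cosk}_n$.*

*Proof.* (1) Proposition 4.6 gives a cover from the $n$-coskeleton of $UX$ to $U\Phi_nX$. It is an equivalence on cells with a given boundary of dimension $>n$. As every boundary lifts along a cover, $\Phi_nX$ is $n$-coskeletal.

(2) If $f$ is an $n$-cover, then $\Phi_nf$ is a cover by (1) and Lemma 1.3. It is an equivalence by Lemma 3.4.

(3) For $0\le k\le n+1$, let $Z^k$ be the restriction of $Z$ along the composite
$$K_k\times\Delta^{n+1-k}\xrightarrow{\rho\times1}\Theta_{\le k}\times\Delta^{n+1-k}\xrightarrow{w_k\times 1}\cdots\xrightarrow{w_n}\Theta_{\le n+1}.$$
We have $Z^0=\delta^*Z$. Each $Z^k(S)$ lies in $\mathrm{CSS}_{n+1-k}$, since it is a limit of spaces and of copies of $Z^k(D_k)=(\delta^*Z)_{1,\dots,1,\bullet,\dots,\bullet}$.

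The maps of discrete models $F\operatorname{sk}_nS\to RS$ are natural in $S\in K_{n+1}$. They induce a map $Z^{n+1}\to\operatorname{cosk}_nRZ$ of presheaves on $K_{n+1}$. This is an equivalence, because $Z$ is $n$-coskeletal.

By equation (1), $u^*Z^{k+1}=v^*Z^k$. The counit $v_!v^*Z^k\to Z^k$ therefore induces a map $\Psi Z^{k+1}\to Z^k$. It is an equivalence by Lemma 4.4 and the triangle identity. Composing these equivalences proves (3). ∎

## 5. The realization of a homotopy model

We keep the notation of Section 4. Let $L:\operatorname{hMod}(C)\to\mathrm{Cat}_\omega$ be the left adjoint of $R$. It satisfies $LFS\simeq S$.

**Proposition 5.1.** *The functor $\Phi_n$ is left adjoint to $R:\mathrm{Cosk}_n\to\operatorname{hMod}(C)$, and the unit is an $n$-cover.*

*Proof.* Write $\Phi=\Phi_n$. For $S$ in $\Theta$, let $\bar S$ be the strict $n$-category obtained by keeping the cells of dimension $\le n$ and identifying parallel $n$-cells. If two cells of $S$ are joined by cells in both directions, they are equal, and the only endomorphisms in $S$ are identities. So the only invertible cells of $\bar S$ are identities, and $\bar S$ lies in $\mathrm{Cosk}_n$.

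The composite $FS\to RS\to R\bar S$ is an $n$-cover. By Proposition 4.8, we get $\Phi FS\simeq\bar S$, naturally in $S\in C$. We may therefore define a natural morphism of homotopy models $\eta:X\to R\Phi X$ by
$$X(S)=\operatorname{Map}(FS,X)\xrightarrow{\ \Phi\ }\operatorname{Map}(\bar S,\Phi X)\to\operatorname{Map}(S,\Phi X).$$

By the Yoneda lemma, a natural transformation $U\to U\Phi$ amounts to a family of $m$-cells of $\overline{D_m}$, for $m\ge0$, compatible with sources and targets. There is only one such family. Indeed, $\overline{D_0}$ has one object, and the image of the top cell of $D_m$ is the only cell of $\overline{D_m}$ with its boundary. Hence $U\eta\simeq\gamma$. So $\eta$ is an $n$-cover, and $\Phi\eta$ is an equivalence.

Let $Z$ be in $\mathrm{Cosk}_n$, and let $S=D_m$ with $m\le n$, so that $\bar S=S$. Consider
$$\operatorname{Map}(S,Z)\to\operatorname{Map}(FS,RZ)\xrightarrow{\ \Phi\ }\operatorname{Map}(S,\Phi RZ).$$
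The first map is an equivalence. The composite is one by Proposition 4.8(3). So $\eta_{RZ}$ is an equivalence in dimensions $\le n$. As its source and target are $n$-coskeletal, it is an equivalence.

We have shown that $R\Phi\eta$ and $\eta R\Phi$ are equivalences. By [L1, Proposition 5.2.7.4], $\eta$ exhibits $R\Phi$ as a localization functor. Since $\Phi R\simeq\mathrm{id}$, the functors $R$ and $\Phi$ identify its essential image with $\mathrm{Cosk}_n$. ∎

**Theorem 5.2.** *For every homotopy model $X$ of a categorical coherator, the unit $X\to RLX$ is a cover.*

*Proof.* Suppose first that $Z=LX$ lies in some $\mathrm{Cat}_r$. Let $b$ be a boundary of dimension $m$ in $X$, and choose $n>\max(m,r)$. By 3.1 and Proposition 5.1, the composite
$$X\to RZ\to R\tau_{n-1}Z$$
is the unit of the adjunction $(\Phi_n,R)$, and hence an $n$-cover. The second map is bijective on the components of the space of cells with boundary $b$. Therefore $X[b]\to Z[b]$ is surjective.

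The objects $FD_m$ are compact generators of $\operatorname{hMod}(C)$. So a general $X$ is a filtered colimit of objects $X'$, each built from the $FD_m$ by finitely many finite colimits. Each $LX'$ lies in some $\mathrm{Cat}_r$, since $\mathrm{Cat}_r$ is closed under colimits. The functor $RL$ preserves filtered colimits, and we conclude by Lemma 1.3. ∎

**5.3. The groupoidal case.** Now let $C$ be a contractible theory, not necessarily free. Let $R:\mathcal S\to\operatorname{hMod}(C)$ be the constant presheaf functor. Its left adjoint is
$$|X|=\operatorname{colim}_{C^{\mathrm{op}}}X.$$
For a model $X$, this is the classifying space of its category of elements.

**Theorem 5.4.** *For every homotopy model $X$ of a contractible theory, the unit $X\to R|X|$ is a cover.*

*Proof.* Choose a categorical coherator $C'$. As $C'$ is free and $C$ is contractible, there is a functor $\phi:C'\to C$ under $\Theta_0$. Fix $n\ge1$ and put $\Phi=\Phi_n\phi^*$. This functor inverts $n$-covers and comes with a natural $n$-cover $\gamma:U\to U\Phi$. Since $FS\to*$ is a cover, we have $\Phi FS\simeq*$.

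Every cell of $\Phi X$ of dimension $m\le n$ comes from a cell $FD_m\to X$, and so factors through $\Phi FD_m\simeq*$. Hence all the cells of $\Phi X$ of positive dimension are invertible. Thus $\Phi X$ is a space, and it is $(n-1)$-truncated by 3.1. Moreover, $\Phi RZ\simeq Z$ naturally for $(n-1)$-truncated spaces $Z$, by Proposition 4.8(3).

The proof of Proposition 5.1 now applies, with $\bar S$ replaced by the point and $\mathrm{Cosk}_n$ by the $(n-1)$-truncated spaces. Here the unit is
$$X(S)=\operatorname{Map}(FS,X)\to\operatorname{Map}(*,\Phi X).$$
We obtain that $\Phi X\simeq\tau_{n-1}|X|$, and that $X\to R\tau_{n-1}|X|$ is an $n$-cover. As in the first paragraph of the previous proof, $X\to R|X|$ is an $(n-1)$-cover. Since $n$ is arbitrary, it is a cover. ∎

## 6. The model structure

In this section, $C$ is a coherator of either kind.

- In the groupoidal case, put $\mathcal T=\mathcal S$ and $\mathbb LX=|X|$.
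- In the categorical case, put $\mathcal T=\mathrm{Cat}^{\mathrm{co}}_\omega$, and let $\mathbb LX$ be the coinductive completion of $LX$.

In both cases, $\mathbb L$ is left adjoint to $R:\mathcal T\to\operatorname{hMod}(C)$. The unit $X\to R\mathbb LX$ is a cover, by Theorem 5.4, or by Theorem 5.2 and 3.5.

**6.1. Weak equivalences.** Two parallel cells of a model are *equivalent* if there is a reversible cell from the first to the second. A morphism of models $f:X\to Y$ is a *weak equivalence* if, for every boundary $b$ of $X$, every element of $Y[fb]$ is equivalent to the image of an element of $X[b]$.

For Batanin–Leinster ω-categories, these are the ω-weak equivalences of [F1]. In an ∞-groupoid every cell of positive dimension is reversible. So, by [A1, Theorem 4.18(4)], we recover the morphisms inducing isomorphisms on $\pi_0$ and on all homotopy groups.

**Proposition 6.2.** *For every model $X$ and every boundary $b$, the unit induces a bijection from the equivalence classes of $X[b]$ to $\pi_0(\mathbb LX)[b]$. A morphism $f$ is a weak equivalence if and only if $\mathbb Lf$ is an equivalence.*

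*Proof.* Two cells of $(\mathbb LX)[b]$ lie in the same component if and only if they are joined by a reversible cell. The unit is a cover, and so it preserves and reflects reversibility. The first assertion follows.

Consequently, $f:X\to Y$ is a weak equivalence if and only if $X\to R\mathbb LY$ is a cover. By Lemma 1.3, this holds if and only if $\mathbb Lf$ is a cover. We conclude by Lemma 3.4. ∎

**Theorem 6.3.** *The category $\operatorname{Mod}(C)$ has a proper combinatorial model structure, with the weak equivalences of 6.1 and the generating cofibrations*
$$F\partial D_m\to FD_m,\qquad m\ge0.$$
*Every object is fibrant. In the groupoidal case, the source maps $FD_m\to FD_{m+1}$ are generating trivial cofibrations.*

*Proof.* Let $I$ be the proposed set of generating cofibrations and $W$ the class of weak equivalences. We use the form of Smith's theorem given in [L1, Section A.2.6]. It provides a left proper combinatorial model structure under three conditions:

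1. $W$ contains the isomorphisms, satisfies two out of three, is closed under filtered colimits, and is generated under them by a set;
2. $W$ is stable under pushout along pushouts of elements of $I$;
3. $W$ contains the maps with the right lifting property with respect to $I$.

By Proposition 6.2, $W$ is the inverse image of the equivalences under the functor $\mathbb L:\operatorname{Mod}(C)\to\mathcal T$. This is a functor between presentable ∞-categories that preserves filtered colimits, which gives (1). By 2.2, it preserves pushouts along cellular extensions, which gives (2). The maps in (3) are the covers, and these are weak equivalences by definition.

Let $i:A\to B$ be a trivial cofibration and $A\to X$ a morphism. Since $\mathbb Li$ is an equivalence, $A\to R\mathbb LX$ extends to $B$. By 2.2, $i$ is a retract of a cellular extension in $\operatorname{hMod}(C)$, so it lifts against the cover $X\to R\mathbb LX$. As $X$ is discrete, this gives a strict extension $B\to X$. Thus every object is fibrant, and right properness follows.

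In the groupoidal case, the source maps are cofibrations. They are weak equivalences because $|FD_m|\simeq*$. Let $p:X\to Y$ be a weak equivalence with the right lifting property with respect to them. Given $y$ in $Y[pb]$, choose $x$ in $X[b]$ and a cell $px\to y$. Lift this cell to one with source $x$. Its target lies in $X[b]$ and maps to $y$, so $p$ is a cover. The small object argument and the retract argument now show that the source maps generate the trivial cofibrations. ∎

**Theorem 6.4.** *The functor $\mathbb L$ induces an equivalence of ∞-categories*
$$\operatorname{Mod}(C)[W^{-1}]\simeq\mathcal T.$$
*Thus Grothendieck ∞-groupoids present spaces, and weak ω-categories present coinductively complete $(\infty,\omega)$-categories.*

*Proof.* The argument is that of Cisinski's approximation theorem [C2, Section 7.6]. Put $\mathcal H=\operatorname{Mod}(C)[W^{-1}]$. This ∞-category has finite colimits, computed from the initial object and pushouts along cofibrations [C2, Section 7.5]. By 2.2, the induced functor $\mathbb L:\mathcal H\to\mathcal T$ preserves them. It is conservative by Proposition 6.2.

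We claim that every map $\mathbb LX\to Z$ factors as $\mathbb LX\to\mathbb LX'\simeq Z$ for some morphism of models $X\to X'$. Start from the adjoint map $X\to RZ$. Attach one cell for each homotopy class of lifting problems against the maps of $I$, and repeat countably many times. This gives a factorization $X\to X'\to RZ$ whose second map is a cover. By Proposition 2.1, $X'$ is a model. By Lemmas 1.3 and 3.4, $\mathbb LX'\to Z$ is an equivalence, which proves the claim. Taking $X$ empty shows that $\mathbb L$ is essentially surjective.

Let $A\to X$ and $A\to Y$ be morphisms of $\mathcal H$, and let $g:\mathbb LX\to\mathbb LY$ be a morphism under $\mathbb LA$. Apply the claim to
$$(g,1):\mathbb L(X\amalg_AY)\to\mathbb LY.$$
We get a morphism $X\amalg_AY\to Y'$, and $Y\to Y'$ is invertible by conservativity. The composite $X\to Y'\simeq Y$ is a lift of $g$ under $A$.

Now take for $A\to X$ the map $S^{j-1}\otimes X\to X$, where $S^{j-1}$ is the sphere and $j\ge0$. We find that $\operatorname{Map}(X,Y)\to\operatorname{Map}(\mathbb LX,\mathbb LY)$ has the lifting property with respect to $S^{j-1}\to*$ for every $j$. It is therefore an equivalence. ∎

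## 7. Comparison theorems

Let $C$ be a groupoidal coherator and $\mathcal M$ a model category in which every object is fibrant. Following [A1, 5.13–5.14], choose a cofibrant and weakly contractible coglobular object of $\mathcal M$, and extend it to a globular functor $C\to\mathcal M$. The extension exists for unbounded $C$ as well, since the proof of [A1, Proposition 5.12] does not use the bound on arities. We obtain an adjunction
$$\mathrm{Re}:\operatorname{Mod}(C)\rightleftarrows\mathcal M:\Pi_\infty.$$

**Theorem 7.1.** *This is a Quillen adjunction. For $X$ in $\mathcal M$, there is a natural equivalence*
$$|\Pi_\infty X|\simeq\operatorname{Map}_{\mathcal M}(*,X)$$
*with the derived mapping space. When $\mathcal M$ is the category of topological spaces, the adjunction is a Quillen equivalence.*

*Proof.* The functor $\mathrm{Re}$ sends the generating cofibrations to the boundary inclusions of the chosen disks, which are cofibrations. It sends the source maps to cofibrations between weakly contractible objects. Hence it is a left Quillen functor, by Theorem 6.3.

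Since $|FD_0|\simeq*$, Theorem 6.4 and the derived adjunction give
$$|\Pi_\infty X|\simeq\operatorname{Map}_{\mathcal H}(FD_0,\Pi_\infty X)\simeq\operatorname{Map}_{\mathcal M}(\mathrm{Re}\,FD_0,X)\simeq\operatorname{Map}_{\mathcal M}(*,X).$$
For topological spaces, both $\operatorname{Map}(*,-)$ and $|-|$ are equivalences onto $\mathcal S$. So the functor induced by $\Pi_\infty$ is an equivalence. ∎

**Corollary 7.2.** *For every Grothendieck ∞-groupoid $G$ and every $m$-cell of $G$, the morphism*
$$G\to G\amalg_{FD_m}FD_{m+1},$$
*obtained by gluing a disk along its source, is a weak equivalence.*

*Proof.* It is a pushout of a trivial cofibration. ∎

**Corollary 7.3.** *Let $C$ be a categorical coherator. Under the equivalence of Theorem 6.4, the weak ω-categories whose cells of dimension $>r$ are reversible correspond exactly to the $(\infty,r)$-categories.*

*Proof.* The unit is surjective on cells, and it preserves and reflects reversibility. ∎

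For $r=0$, this is the homotopy hypothesis for Batanin's weak ω-groupoids, a question studied in [Be] and [C1].

**7.4. Truncated models.** Let $C$ be a bounded coherator of either kind, and let $n\ge0$. Let $\operatorname{Mod}_n(C)$ consist of the models whose cells of dimension $>n$ are identities. We call them *weak $n$-categories* or *$n$-groupoids*, according to the kind of $C$. For groupoids, the next theorem should be compared with [HL], where the homotopy hypothesis in dimension $n$ is deduced from the existence of a semi-model structure.

**Theorem 7.5.** *The category $\operatorname{Mod}_n(C)$ has a combinatorial model structure whose weak equivalences and fibrations are those of $\operatorname{Mod}(C)$. The functor $\mathbb L$ identifies its underlying ∞-category with that of $(n,n)$-categories in the categorical case, and with that of homotopy $n$-types in the groupoidal case.*

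*Proof.* *1. The reflection.* For a model $X$, let $tX$ be the following globular set. It has the same cells as $X$ in dimensions $<n$. Its $n$-cells are those of $X$ modulo the equivalence relation generated by the $(n+1)$-cells. It has only identities in higher dimensions.

Every map from a globular sum to $tX$ lifts to $X$: choose the same representative for $n$-cells of the sum that are linked by $(n+1)$-cells, and use identities in higher dimensions. We show by induction along the tower that each generator $h:D_m\to S$ descends to $tX$.

- If $m<n$, this is clear, since $\dim S\le m$.
- If $m>n$, the class of the output is determined by its boundary, which is given by earlier operations.
- If $m=n$, two maps $S\to X$ with the same image in $tX$ are connected by a zigzag of maps $S\langle1\rangle\to X$, where $S\langle1\rangle$ is formed with $k=n$. There is a cell $\iota_0h\to\iota_1h$ in $FS\langle1\rangle$, by Lemma 4.2 or by contractibility. So the two outputs have the same class.

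Thus $tX$ is a model, and $t$ is left adjoint to the inclusion of $\operatorname{Mod}_n(C)$.

*2. The model structure.* The functor $t$ preserves covers, because zigzags of $(n+1)$-cells lift along covers. Since every object is fibrant, $t$ preserves weak equivalences by Ken Brown's lemma.

Let $A\to B$ be a trivial cofibration. A pushout of $tA\to tB$ in $\operatorname{Mod}_n(C)$ has the form $X=tX\to t(X\amalg_AB)$, and so is a weak equivalence. The subcategory $\operatorname{Mod}_n(C)$ and the class $W$ are closed under filtered colimits. The transfer theorem [Hi, Theorem 11.3.2] therefore gives the model structure.

*3. The homotopy theory.* Both $t$ and the inclusion preserve weak equivalences. So their adjunction descends to the localizations, and its counit remains invertible. Hence $\operatorname{Mod}_n(C)[W^{-1}]$ is a full subcategory of $\mathcal T$. We show that it consists of the objects of $\mathcal T$ that are $(n,n)$-categories; among spaces, these are the $n$-types.

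Let $X$ be in $\operatorname{Mod}_n(C)$ and put $Z=\mathbb LX$. Since the unit is a cover, the cells of $Z$ of dimension $>n$ are invertible, and $Z[b]$ is empty or connected in every dimension $>n$. By completeness, $Z[b]$ is discrete in dimension $n$.

Conversely, let $X$ be a model such that $\mathbb LX$ is an $(n,n)$-category. Two parallel $n$-cells of $X$ with the same class in $tX$ have the same image in $\mathbb LX$, and so are joined by an $(n+1)$-cell. Moreover, every boundary of $X$ of dimension $>n+1$ has a filler. Hence $X\to tX$ is a cover, and $\mathbb LX\simeq\mathbb L\,tX$. ∎
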